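\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{con}[lem]{Conjecture}
\numberwithin{equation}{section}

\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\dist}{dist}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\P{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cI{\mathcal{I}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\cS{\mathcal{S}}
\newcommand{\eps}{\epsilon}
\newcommand{\res}{\mathbin{\llcorner}}

\title{Systoles and the Probability of Error\\ in Random \v{C}ech Complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

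\begin{document}
\maketitle

\begin{abstract}
We find the exact exponential rate of the probability that a random \v{C}ech complex misses part of the homology of a closed Riemannian manifold $M$. Suppose that $M$ has dimension $d$ and unit volume, that the sample has intensity $n$, and that the radius satisfies $r\to0$ and $nr^d\to\infty$. For $0<k<d$ with $H_k(M)\ne0$, persistent homology then returns the wrong $k$-th Betti number with probability
\[
\exp\big(-(1+o(1))\,\omega_k\,nr^k\sys_{d-k}(M)\big).
\]
Here $\omega_k$ is the volume of the unit $k$-ball, and $\sys_{d-k}(M)$ is the least area of a homologically nontrivial $(d-k)$-cycle. The same law holds at bounded degree once the uncovered set is subcritical, with a surface tension that does not depend on $M$. A dual law, governed by $\sys_k(M)$, holds at low density. Conditioned on an error, the sample avoids a cycle that is close to an area minimizer. The results hold in every codimension and over every finite field.
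\end{abstract}

%=====================================================================
\section{Introduction}

\subsubsection*{Motivation}

Let $\cC_r$ be the \v{C}ech complex of radius $r$ on about $n$ random points of a closed Riemannian manifold $M$ of dimension $d$. The basic question of topological inference is how reliably the homology of $M$ can be read from such a complex.

The first guarantees, due to Niyogi, Smale and Weinberger \cite{NSW}, ask the balls around the sample to cover $M$. The transition to \emph{homological connectivity}, where $H_k(\cC_r)\cong H_k(M)$, takes place when a ball holds $\log n+O(\log\log n)$ points on average. This was proved by Bobrowski and Weinberger \cite{BW} for the flat torus and by Bobrowski and Oliveira \cite{BO} for every $M$. Bobrowski \cite{Bob} later found the exact thresholds on the torus. The leading terms do not see the Riemannian metric, and \cite{BO} leaves open whether finer asymptotics do.

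In applications one does not wait for homological connectivity. Persistent homology discards the small cycles \cite{CEH,CO}, so it is enough that every class of $M$ be represented in $\cC_r$. Such representatives are called \emph{giant cycles}, and in degrees $k<d$ they appear when the expected degree is still bounded. This was shown by Bobrowski and Skraba \cite{BS} on the torus. Gorski \cite{Gor} identified the threshold for $k=1$ on every manifold, and lattice models are studied in \cite{DKS}.

A statistical theory also needs the probability of error. Arguments based on coverage \cite{NSW,CGLM} bound it by $Cr^{-d}e^{-cnr^d}$, which says nothing at bounded degree. In that regime \cite{BS} gives the bound $e^{-cn^{1/d}}$ on the torus.

In this paper we determine the logarithm of this probability, including the constant, on every closed Riemannian manifold. The answer does depend on the metric. It is governed by the \emph{systoles} of $M$ \cite{Gro}, the least areas of homologically nontrivial cycles. The most likely way to lose a $k$-dimensional class is for the sample to avoid a minimal surface of dimension $d-k$.

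\subsubsection*{Main Result}

Let $M$ be a closed connected Riemannian manifold of dimension $d\ge2$ and volume $1$. Homology is taken over a finite field $\F$, and we assume that $M$ is orientable unless $\F$ has characteristic $2$. Let $\cP_n$ be a homogeneous Poisson process on $M$ with intensity $n$, and let $\cC_r$ be the nerve of the closed balls of radius $r$ around its points. We write $\Lambda=n\omega_dr^d$, where $\omega_d$ is the volume of the unit ball in $\R^d$. The number of giant $k$-cycles is
\[
\gamma_k(r):=\operatorname{rank}\big(H_k(\cC_r)\to H_k(M)\big)\le\beta_k(M).
\]

For $1\le j\le\beta_m(M)$, let $\sys_m^{(j)}(M)$ be the least $m$-dimensional area of a union of $j$ rectifiable $m$-cycles whose classes in $H_m(M)$ are linearly independent (see Section \ref{sec:gmt}). The usual systole is $\sys_m(M)=\sys_m^{(1)}(M)$.

Consider also the unit balls around a Poisson process in $\R^d$ with intensity $\lambda/\omega_d$. Their union has an unbounded component when $\lambda$ is above a critical value $\lambda_c$. Its complement has one when $\lambda$ is below a critical value $\bar\lambda_c$. We have $0<\lambda_c\le\bar\lambda_c<\infty$ (see \cite{BS}). Set $\lambda^*_1=\lambda_c$, and $\lambda^*_k=\bar\lambda_c$ for $k\ge2$. Finally, let $\vartheta_k$ be the least density of a covering of $\R^k$ by unit balls \cite{Rog}.

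\begin{thm}\label{thm:main}
Let $1\le k\le d-1$. There are positive continuous functions $\tau_k$ on $(\lambda_k^*,\infty)$ and $\sigma_k$ on $(0,\lambda_c)$, depending only on $d$, $k$ and $\F$, with the following properties. For every $M$ and every $1\le j\le\beta_k(M)$, as $n\to\infty$ and $r\to0$:
\begin{enumerate}
\item[(a)] If $\liminf\Lambda>\lambda_k^*$, then
\[
-\log\P\big(\gamma_k(r)\le\beta_k(M)-j\big)\ \sim\ \tau_k(\Lambda)\,\frac{\sys^{(j)}_{d-k}(M)}{r^{d-k}}.
\]
\item[(b)] If $\limsup\Lambda<\lambda_c$, then
\[
-\log\P\big(\gamma_k(r)\ge j\big)\ \sim\ \sigma_k(\Lambda)\,\frac{\sys^{(j)}_{k}(M)}{r^{k}}.
\]
\end{enumerate}
Moreover,
\[
\tau_k(\lambda)\sim\frac{\omega_k}{\omega_d}\,\lambda\quad(\lambda\to\infty),
\qquad
\sigma_k(\lambda)\sim\frac{\vartheta_k}{\omega_k}\,\log\frac1\lambda\quad(\lambda\to0).
\]
\end{thm}

The theorem allows $\Lambda$ to tend to $0$ or to $\infty$ at any speed. For $k=1$ it covers every density except the critical one. For $k\ge2$ it does not cover the interval $[\lambda_c,\bar\lambda_c]$ (see Section \ref{sec:disc}).

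On the unit torus $\sys_m=1$ for all $m$. For constant $\Lambda$ the two probabilities are then $\exp(-\Theta(n^{1-k/d}))$ and $\exp(-\Theta(n^{k/d}))$. So the exponent $n^{1/d}$ of \cite{BS} has the right order in (a) only for $k=d-1$, and in (b) only for $k=1$.

The standard estimator of $\beta_k(M)$ is the persistent Betti number $\beta_k(r,s)$, the rank of $H_k(\cC_r)\to H_k(\cC_s)$. Theorem \ref{thm:main} gives its exact error exponent.

\begin{cor}\label{cor:persistent}
Let $1\le k\le d-1$ and $\beta_k(M)\ge1$, and fix $s>0$ smaller than the convexity radius of $M$. If $r\to0$ and $\liminf\Lambda>\lambda^*_k$, then
\[
-\log\P\big(\beta_k(r,s)\ne\beta_k(M)\big)\sim\tau_k(\Lambda)\,r^{k-d}\sys_{d-k}(M).
\]
If $\Lambda\to\infty$, the right-hand side is asymptotic to $\omega_k\,nr^k\sys_{d-k}(M)$.
\end{cor}

We can also describe how the rare events occur. Call a $j$-tuple of $m$-cycles \emph{minimizing} if it attains $\sys_m^{(j)}(M)$. Distances between cycles are measured in the flat norm.

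\begin{thm}\label{thm:cond}
Fix $\eps>0$, and condition on the event in Theorem \ref{thm:main}(a), under the hypothesis stated there. With probability tending to $1$, there is a $j$-tuple of $(d-k)$-cycles that is within $\eps$ of a minimizing tuple and stays at distance more than $(1-\eps)r$ from $\cP_n$.

Similarly, condition on the event in Theorem \ref{thm:main}(b). With probability tending to $1$, the balls of radius $(1+\eps)r$ around $\cP_n$ cover a $j$-tuple of $k$-cycles that is within $\eps$ of a minimizing tuple.
\end{thm}

The closest earlier results are the Wulff constructions of Cerf \cite{Cerf}, Bodineau \cite{Bod} and Cerf and Pisztora \cite{CP}, which build on the surface-order estimates of \cite{Pis,PP}. They concern hypersurfaces in lattice models. In higher codimension, the area law for a flat rectangular loop goes back to Aizenman, Chayes, Chayes, Fr\"ohlich and Russo \cite{ACCFR}. For the existence of its constant in all dimensions, see Duncan and Schweinhart \cite{DS}.

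\subsubsection*{Outline of the proof}

By duality, both events in Theorem \ref{thm:main} say that a random open set contains $j$ independent cycles. In (b) this set is the union of the balls, and in (a) it is the uncovered set. We treat the two cases together.

The overall plan is that of \cite{Cerf,CP}: exponential tightness, a covering by flat pieces, and a local estimate. The local estimate there works with the two sides of an interface, and in higher codimension a cycle has no sides. We use flat chains instead, and proceed as follows.

In Section \ref{sec:local} we show that it is enough to consider cycles of bounded area. These form a compact set. In Section \ref{sec:tension} we define the surface tension as the cost per unit area of spanning the boundary of a flat cube in $\R^d$, and we compute its asymptotics.

Section \ref{sec:upper} contains the upper bound. If a random cycle is close to a given one, we cut it into pieces that almost span the boundaries of disjoint flat cubes. The deformation theorem covers the defect by few balls of radius $r$. The defect is random, and a union bound over its position would be too costly. We repair it instead by a slight change of intensity, an idea from \cite{ACCFR}.

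The lower bound, in Section \ref{sec:lower}, glues small spanning surfaces along a minimizing cycle. Section \ref{sec:proof} combines the two bounds. Sections \ref{sec:prelim} and \ref{sec:gmt} collect the tools.

%=====================================================================
\section{Preliminaries}\label{sec:prelim}

\subsection{Giant cycles and duality}

We write $B(x,r)$ for a closed ball, $\rho(x)=\dist(x,\cP_n)$, and $U_r=\{\rho\le r\}$. All radii are smaller than the convexity radius of $M$.

If $s>r$ is close enough to $r$, the open balls of radius $s$ around $\cP_n$ have nerve $\cC_r$. The Nerve Lemma then identifies $H_k(\cC_r)$ with $H_k(\{\rho<s\})$, compatibly with inclusions \cite{CO}. This defines the map $H_k(\cC_r)\to H_k(M)$. For an open set $O\subset M$, let $\rk_m(O)$ be the rank of $H_m(O)\to H_m(M)$.

\begin{lem}\label{lem:duality}
For every $s>r$,
\[
\rk_k\{\rho<r\}\le\gamma_k(r)\le\rk_k\{\rho<s\},
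\qquad
\beta_k(M)-\gamma_k(r)=\rk_{d-k}\{\rho>r\}.
\]
\end{lem}

\begin{proof}
The inequalities follow from the identification above. It also shows that $\gamma_k(r)$ is the rank of the restriction $H^k(M)\to\check H^k(U_r)$ in \v{C}ech cohomology. The kernel of this restriction is the image of $\check H^k(M,U_r)$. Poincar\'e--Lefschetz duality \cite[Section VI.8]{Bre} identifies it with the image of $H_{d-k}(M\setminus U_r)$ in $H_{d-k}(M)$.
\end{proof}

On the torus this duality is used in \cite{BS}.

\subsection{The two phases}

The following notation lets us prove both parts of Theorem \ref{thm:main} at once.
\[
\begin{array}{l|cccc}
\text{phase}&\cO_r&m&x^{[\eta]}&h(\lambda)\\ \hline
\text{occupied}&\{\rho<r\}&k&e^{\eta}x&\log(2+1/\lambda)\\
\text{vacant}&\{\rho>r\}&d-k&e^{-\eta}x&\lambda
\end{array}
\]
In either phase $\cO_r$ is open. For $\eta>0$, replacing $r$ by $r^{[\eta]}$ or $n$ by $n^{[\eta]}$ makes it larger. If $0<\eta\le1$, then $\cO_{r^{[\eta]}}$ contains the $(\eta r/2)$-neighborhood of $\cO_r$. Multiplying $\lambda$ by $e^{\pm\eta}$ changes $h(\lambda)$ by a factor of at most $e^{2\eta}$.

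We call $\lambda\in[0,\infty]$ \emph{admissible} in each of the following cases:
\begin{itemize}
\item[(O)] the phase is occupied and $0\le\lambda<\lambda_c$;
\item[(V)] the phase is vacant and $\bar\lambda_c<\lambda\le\infty$;
\item[(V$'$)] the phase is vacant, $m=d-1$ and $\lambda_c<\lambda<\infty$.
\end{itemize}
The admissible values form an open subset of $[0,\infty]$. From now on we assume that $r\to0$ and that $\Lambda$ converges to an admissible $\lambda$. The scale of the exponents is
\[
v:=h(\Lambda)\,r^{-m}\to\infty .
\]

The \emph{Euclidean model} with parameter $\Lambda$ is the same construction in $\R^d$, with $r=1$ and intensity $\Lambda/\omega_d$. We write $\P_\Lambda$ for its law and $\cO$ for its phase. The letter $X$ stands for either $M$ or $\R^d$. Statements about $M$ are meant for large $n$, and statements about $\R^d$ for all $\Lambda$ in a neighborhood of $\lambda$. The constants $c,C>0$ may change from line to line. They do not depend on $n$, $r$, $\Lambda$ or $\eta$.

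\subsection{The Poisson process}

Most of our events say that $\cO_r$ contains some member of a given family of compact sets. This is an open condition on the sample, so these events are measurable. In a given phase they are all increasing or all decreasing. They are therefore positively correlated, by Harris' inequality \cite[Theorem 20.4]{LP}.

Let $N_r(A)$ be the least number of balls of radius $r$ that cover $A$. Partition $X$ into the Voronoi \emph{cells} of a maximal $(r/3)$-separated set. Each cell has diameter less than $r$, and its expected number of points lies between $c\Lambda$ and $C\Lambda$.

In the occupied phase we call a cell \emph{favorable} if it contains a sample point. In the vacant phase we call it favorable if it contains none. At most $CN_r(A)$ cells meet the closed $r$-neighborhood of a compact set $A$. If all of them are favorable, then $A\subset\cO_r$. Hence
\begin{equation}\label{eq:force}
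\P(A\subset\cO_r)\ge\exp\big(-Ch(\Lambda)N_r(A)\big).
\end{equation}

The next lemma allows $A$ to depend on the sample. It is a continuum version of the sprinkling inequality of \cite{ACCFR}. A subscript on $\P$ indicates the intensity.

\begin{lem}\label{lem:sprinkle}
Let $\cE$ be a family of open subsets of $M$, closed under passing to larger open sets, such that $\{\cO_r\in\cE\}$ is measurable. Let $F$ be an event on which there is a compact set $A$ with $N_r(A)\le J$, such that every open set containing $\cO_r\cup A$ belongs to $\cE$. Then, for $0<\eta\le1$,
\[
\P_n(F)\le\exp\big(C\log(2/\eta)\,h(\Lambda)J\big)\ \P_{n^{[\eta]}}(\cO_r\in\cE).
\]
\end{lem}

\begin{proof}
We modify the sample at random, so that its phase grows to a set $\cO'_r$.

In the occupied phase, add an independent Poisson process of intensity $(e^\eta-1)n$. Each cell independently receives a new point with probability at least $c\eta\min(\Lambda,1)$.

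In the vacant phase, consider a cell with mean $\mu$, and put $\mu'=e^{-\eta}\mu$. Empty this cell, independently of everything else, with probability
\[
\delta=\frac{e^{-\mu'}-e^{-\mu}}{1-e^{-\mu}}\ \ge\ \frac{e^{-\mu}(\mu-\mu')}{\mu}\ \ge\ \frac\eta2\,e^{-\mu}.
\]
The cell is now nonempty with probability $1-e^{-\mu'}$. A Poisson variable conditioned to be positive is stochastically increasing in its parameter. So the modified sample can be coupled to contain a Poisson process of intensity $e^{-\eta}n$.

In both phases we obtain $\P(\cO'_r\in\cE)\le\P_{n^{[\eta]}}(\cO_r\in\cE)$. Now fix an original sample in $F$, and a corresponding set $A$. With probability at least $\exp(-C\log(2/\eta)h(\Lambda)J)$, the modification makes all the cells near $A$ favorable. In that case $\cO'_r\in\cE$. Integrating over $F$ proves the lemma.
\end{proof}

An \emph{$\eta$-chart} is a $C^1$ embedding $\phi:\Omega\to M$ of an open set $\Omega\subset\R^d$ that changes distances by a factor of at most $e^\eta$.

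\begin{lem}\label{lem:compare}
Let $\phi:\Omega\to M$ be an $\eta$-chart. Let $\Omega'\subset\Omega$ be a compact set such that the closed $r$-neighborhood of $\phi(\Omega')$ lies in $\phi(\Omega)$. Then $\cP_n$ can be coupled with Euclidean models $\cO^-$ and $\cO^+$, with parameters $\Lambda^{[-2d\eta]}$ and $\Lambda^{[2d\eta]}$, so that
\[
\Omega'\cap\big(r^{[-\eta]}\cO^-\big)\ \subset\ \Omega'\cap\phi^{-1}(\cO_r)\ \subset\ r^{[\eta]}\cO^+ .
\]
\end{lem}

\begin{proof}
The process $\phi^{-1}(\cP_n)$ is Poisson, with intensity between $e^{-d\eta}n$ and $e^{d\eta}n$. For $x\in\Omega'$, the preimage of $B(\phi(x),r)$ lies between the Euclidean balls of radii $e^{-\eta}r$ and $e^\eta r$ around $x$. The lemma follows by thinning, superposition and scaling.
\end{proof}

\subsection{Continuum percolation}

We use two known results about the Euclidean model. Both are also recalled in \cite[Section 2.2]{BS}.

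\begin{thm}[\cite{DRT}]\label{thm:sharp}
In cases (O) and (V), with $0<\lambda<\infty$, there is $c>0$ with the following property. For $R\ge1$, the $\P_\lambda$-probability that $\cO$ contains a path from the origin to distance $R$ is at most $e^{-cR}$.
\end{thm}

\begin{thm}[{\cite[Proposition 2]{PP}}]\label{thm:unique}
Let $\lambda>\lambda_c$ and $0<a<1$. Consider the union of the balls whose centers lie in a cube of side $R$. With $\P_\lambda$-probability tending to $1$ as $R\to\infty$, one of its components crosses the cube in all directions, and all the others have diameter less than $aR$.
\end{thm}

%=====================================================================
\section{Geometric Measure Theory Ingredients}\label{sec:gmt}

\subsection{Flat chains}

Let $G=\F^j$, with the norm that equals $1$ on every nonzero element. By a \emph{chain} we mean a compactly supported flat chain of finite mass in $X$, with coefficients in $G$ or in $\F$. We write $\Area(T)$ for its mass, $\spt T$ for its support, and $T\res B$ for its restriction to $B$. A chain is \emph{in} a set if its support is. Linear maps between $\F$ and $G$ induce maps of chains, which commute with $\partial$ and do not enlarge supports. The flat norm is
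\[
\cF(T)=\inf\{\Area(R)+\Area(Q):\ T=R+\partial Q\}.
\]

Fix an isometric embedding $M\subset\R^N$. We use the following standard facts \cite{Fle,Wdef,Wrect}. See also \cite[Sections 4.2--4.4]{Fed}.

\begin{itemize}
\item[(G1)] \emph{Rectifiability.} Every $m$-chain is a countable sum $\sum_ig_i[E_i]$. Here $g_i\ne0$, and the $E_i$ are disjoint Borel subsets of oriented $m$-dimensional $C^1$ submanifolds $\Sigma_i\subset X$. Its area is $\sum_i\cH^m(E_i)$.

\item[(G2)] \emph{Compactness and homology.} The cycles in $M$ of area at most $K$ form a compact set in the flat norm, and area is lower semicontinuous. Chains compute the singular homology of open subsets of $X$. The homology class of a cycle in $M$ is locally constant in the flat norm.

\item[(G3)] \emph{Slicing.} Let $Q$ and $\partial Q$ be chains, and let $u$ be a Lipschitz function. The slice
\[
\langle Q,u,s\rangle=\partial(Q\res\{u<s\})-(\partial Q)\res\{u<s\}
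\]
is supported in $\spt Q\cap\{u=s\}$, and $\int\Area\langle Q,u,s\rangle\,ds\le\operatorname{Lip}(u)\Area(Q)$.

\item[(G4)] \emph{Deformation.} Let $R$ be an $m$-chain in $M$ whose boundary has finite mass, and let $\delta$ be small. Then $R=P+S+\partial Q$, where $Q$ is supported within $C\delta$ of $\spt R$, and $S$ within $C\delta$ of $\spt\partial R$. The chain $P$ is the nearest-point projection to $M$ of a combination of $m$-faces of a cubical grid of mesh $\delta$ in $\R^N$. These faces lie within $C\delta$ of $\spt R$, and there are at most $C\delta^{-m}\Area(R)$ of them.
\end{itemize}

\subsection{Systoles}

A $G$-cycle is a $j$-tuple of $\F$-cycles. By (G1), its area is the area of their union. We call it \emph{essential} if the $j$ homology classes are linearly independent. Let $\cI$ be the set of essential $m$-cycles in $M$, and define
\[
\sys_m^{(j)}(M):=\inf_{T\in\cI}\Area(T).
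\]
An open set $O$ contains an essential cycle if and only if $\rk_m(O)\ge j$.

By (G2), the set $\cI$ is closed, and area attains its minimum on every nonempty closed set of cycles. In particular the systole is attained, and so it is positive.

\subsection{Two approximation lemmas}

The first lemma turns a bound on area into a bound on covering numbers, which is what \eqref{eq:force} and Lemma \ref{lem:sprinkle} require.

\begin{lem}\label{lem:thin}
Let $R$ be an $m$-chain in $M$ whose boundary has finite mass. There is a chain $R'$ within $Cr$ of $\spt R$ such that $R-R'$ is a boundary and
\[
N_r(\spt R')\le Cr^{-m}\Area(R)+CN_r(\spt\partial R).
\]
\end{lem}

\begin{proof}
Apply (G4) with $\delta=r$, and take $R'=P+S$.
\end{proof}

\begin{lem}\label{lem:flat}
Let $T$ be an $m$-cycle in $M$, and let $0<\eta\le1$. There are finitely many $\eta$-charts $\phi_i:\Omega_i\to M$ with disjoint images, and elements $g_i\in G\setminus\{0\}$, with the following properties. Each $\Omega_i$ is an open cube containing a closed cube $[-a_i,a_i]^d$. With $D_i=[-a_i,a_i]^m\times\{0\}$, we have
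\[
\Area\Big(T-\sum_ig_i\,\phi_{i\#}[D_i]\Big)\le\eta .
\]
Consequently, writing $|D_i|=(2a_i)^m$,
\begin{equation}\label{eq:areas}
e^{-m\eta}(\Area(T)-\eta)\le\sum_i|D_i|\le e^{m\eta}(\Area(T)+\eta).
\end{equation}
\end{lem}

\begin{proof}
Write $T=\sum_lg_l[E_l]$ as in (G1), and let $E=\bigcup_lE_l$. At $\cH^m$-almost every $x\in E_l$, the sets $\Sigma_l\setminus E_l$ and $E\setminus E_l$ have $m$-density zero. At such a point choose a $C^1$ chart $\phi$ such that $\phi(0)=x$, the differential $d\phi_0$ is an isometry, and $\phi$ maps $\R^m$ locally onto $\Sigma_l$, preserving orientation.

Let $\eta'>0$, and put $B_a=\phi([-a,a]^d)$. For all small $a$, the map $\phi$ is an $\eta$-chart near $[-a,a]^d$, we have $\cH^m(E\cap B_a)\ge a^m$, and
\[
\Area\big(T\res B_a-g_l\,\phi_\#\big[[-a,a]^m\big]\big)\le\eta'\,\cH^m(E\cap B_a).
\]
For any disjoint family of such sets, the sum of the $m$-th powers of the diameters is finite. Vitali's theorem for Hausdorff measures \cite[Theorem 1.10]{Fal} therefore gives a finite disjoint family that covers $E$ up to measure $\eta/2$.

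Choose $\eta'$ with $\eta'\Area(T)\le\eta/2$. The sets in the family are compact, so they have disjoint neighborhoods of the required form.
\end{proof}

%=====================================================================
\section{Localizing the Cycles}\label{sec:local}

A cycle in $\cO_r$ could a priori spread through all of $M$. In this section we confine it to a small region, by a coarse-graining in the spirit of \cite{Pis}.

\subsection{Marked blocks}

Fix $\ell\ge3$, and choose a maximal $\ell r$-separated set of \emph{sites} in $X$. The \emph{blocks} $B_x=B(x,\ell r)$ around the sites cover $X$. Two sites are adjacent if their blocks meet. The degrees in this graph are bounded by a constant $\Delta=\Delta(d)$.

In cases (O) and (V), a site $x$ is \emph{marked} if $\cO_r$ contains a path from $B_x$ to the complement of $B(x,2\ell r)$.

In case (V$'$), call a component of $U_r$ \emph{small} if any two of its sample points are within $(\ell-2)r$ of each other, and \emph{large} otherwise. A small component has diameter at most $\ell r$. A site $x$ is \emph{marked} unless both of the following hold:
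\begin{enumerate}
\item[(i)] $B_x$ contains a sample point of a large component.
\item[(ii)] Any two sample points in $B(x,7\ell r)$ that belong to large components are joined by a sequence of intersecting balls with centers in $B(x,10d\ell r)$.
\end{enumerate}
Whether a sample point $p$ belongs to a large component is determined by the sample in $B(p,\ell r)$. Thus in all cases the mark of $x$ depends only on the sample in $B(x,11d\ell r)$.

For a set $\Gamma$ of sites, let $\cl\Gamma$ consist of $\Gamma$ and all the marked sites joined to it by paths of marked sites.

\begin{lem}\label{lem:peierls}
We can choose $\ell$ so that, for every finite nonempty $\Gamma$ and every $i\ge0$,
\[
\P(|\cl\Gamma|\ge i)\le\exp\big(h(\Lambda)(C|\Gamma|-ci)\big).
\]
\end{lem}

\begin{proof}
Let $p$ be the supremum over the sites of the probability of being marked. We first show that if $0<\lambda<\infty$, then $\limsup p$ can be made as small as we like by taking $\ell$ large.

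In cases (O) and (V), apply Lemma \ref{lem:compare} in normal coordinates, with a small $\eta$. A mark then forces $\cO^+$ to contain a path from $B(0,5\ell/4)$ to the complement of $B(0,7\ell/4)$. Cover the inner ball by $C\ell^d$ unit balls. By Harris' inequality, \eqref{eq:force} and Theorem \ref{thm:sharp}, the probability of such a path is at most $C\ell^de^{-c\ell}$.

In case (V$'$), the mark is determined by comparing finitely many distances with fixed multiples of $r$. In the Euclidean model, equality in any of these comparisons has probability zero. So $p$ converges to the probability of a mark under $\P_\lambda$.

To bound that probability, apply Theorem \ref{thm:unique} with a small $a$ to the cube of side $16\ell$ centered at $x$. A sample point of a large component in $B(x,7\ell)$ lies in a connected union of balls that are centered in this cube and whose union has diameter more than $\ell-2$. It therefore belongs to the crossing component, which gives (ii). For the same reason, the crossing component of the cube of side $\ell/\sqrt d$ centered at $x$ is part of that of the larger cube. This gives (i).

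If $\lambda=0$, a mark requires a sample point near $B_x$. If $\lambda=\infty$, it requires an empty cell near $B_x$. In both cases we take $\ell=3$ and obtain $p\le e^{-ch(\Lambda)}$, with $h(\Lambda)\to\infty$.

Any set of $i$ sites contains $i/C(d)$ sites whose marks are independent. So in all cases we can arrange that $i$ given sites are all marked with probability at most $q^i$, where $q=2^{-\Delta-1}e^{-ch(\Lambda)}$.

An exploration of $\cl\Gamma$, starting from $\Gamma$, examines at most $\Delta$ marks per site found. Hence $\cl\Gamma$ has at most $2^{\Delta i}$ possible values of size $i$, and
\[
\P(|\cl\Gamma|\ge i)\le\sum_{i'\ge i}2^{\Delta i'}q^{\,i'-|\Gamma|}\le2q^{-|\Gamma|}e^{-ch(\Lambda)i}.\qedhere
\]
\end{proof}

From now on $\ell$ is fixed as in this lemma.

\subsection{Erasing a cycle from the unmarked blocks}

\begin{lem}\label{lem:erase}
Let $S$ be an $m$-chain in $\cO_r$ with coefficients in $\F$. Let $\Gamma$ be the set of sites within $11d\ell r$ of $\spt\partial S$. There is a chain $S'$ in $\cO_r$ such that $S-S'$ is a boundary in $X$, and $S'$ lies in the union of the blocks whose sites are marked or belong to $\Gamma$.
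\end{lem}

\begin{proof}
Call a site \emph{free} if it is unmarked and not in $\Gamma$. It is enough to make $S'$ avoid the blocks of the free sites.

\medskip\noindent\textbf{Cases (O) and (V).}
The support of $S$ meets finitely many components of $\cO_r$. Suppose that one of them, $W$, meets the block of a free site $x$. Then $W\subset B(x,2\ell r)$, and this ball is disjoint from $\spt\partial S$. So $S\res W$ is a cycle in a ball, and hence a boundary. We obtain $S'$ by removing all these pieces.

\medskip\noindent\textbf{Case (V$'$).}
Now $m=d-1$, and $d$-chains are $\F$-valued functions on $X$. For a free site $x$, let $B_x^*$ be the open ball of radius $11d\ell r$ around it. The chain $S$ has no boundary in this ball. So inside it, $S$ is the boundary of a function $u_x$. This function is unique up to an additive constant, and is locally constant off $\spt S$.

In particular $u_x$ is constant on connected subsets of $U_r\cap B_x^*$. By (i) and (ii), we can normalize it to vanish at all the sample points of large components in $B(x,7\ell r)$. It then vanishes near every point of a large component in $B(x,3\ell r)$.

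Let $x$ and $y$ be free sites with $\dist(x,y)\le6\ell r$. The difference $u_x-u_y$ is constant on the convex set $B_x^*\cap B_y^*$. It vanishes at the sample point in $B_y$ given by (i), so it is zero. The functions $u_x$ therefore combine into one function $u$ on the union $Y$ of the open balls of radius $3\ell r$ around the free sites. Moreover, $u$ vanishes outside a bounded set.

Let $E_0$ be the union of the blocks of the free sites and of the small components that meet them. This is a closed subset of $Y$. The components of $U_r$ form a locally finite family of closed sets. So we can choose a closed neighborhood $E\subset Y$ of $E_0$, with piecewise smooth boundary, that meets no other small component. Put
\[
S'=S-\partial(u\mathbf 1_E).
\]
This chain vanishes in the interior of $E$, and so it avoids the blocks of the free sites.

Its support lies in $\spt S\cup(\partial E\cap\spt u)$. Every point of $\partial E\cap U_r$ belongs to a large component, and $u$ vanishes near such a point. Hence $S'$ is disjoint from $U_r$, as required.
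\end{proof}

\subsection{Tame cycles}

Call an $m$-cycle $Z$ in $M$ \emph{$K$-tame} if $\Area(Z)\le K$ and $N_r(\spt Z)\le Kr^{-m}$.

\begin{prop}\label{prop:tame}
For every $H>0$ and $0<\eta\le1$ there is $K$ such that the following holds outside an event of probability at most $e^{-Hv}$. If $\rk_m(\cO_r)\ge j$, then $\cO_{r^{[\eta]}}$ contains a $K$-tame essential cycle.
\end{prop}

\begin{proof}
There are $O(r^{-d})$ sites. By Lemma \ref{lem:peierls} and a union bound, we can choose $K_0$ so that, outside an event of probability at most $e^{-Hv}$, every connected cluster of marked sites has at most $K_0r^{-m}$ elements.

Apply Lemma \ref{lem:erase} with $\Gamma=\emptyset$. It shows that the image of $H_m(\cO_r)$ in $H_m(M)$ is spanned by cycles in $\cO_r$ that each lie in the blocks of a single cluster. Choose $j$ of these with independent classes. They form an essential cycle $Z_0$ in $\cO_r$ with $N_r(\spt Z_0)\le CK_0r^{-m}$.

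Now apply (G4) to $Z_0$ with $\delta=c\eta r$. The resulting cycle $Z=P$ is homologous to $Z_0$. It lies within $\eta r/2$ of $\spt Z_0$, and hence in $\cO_{r^{[\eta]}}$. It is made of at most $C\eta^{-N}N_r(\spt Z_0)$ faces, each of area at most $Cr^m$. Thus $Z$ is $K$-tame for a suitable $K$.
\end{proof}

%=====================================================================
\section{The Surface Tension}\label{sec:tension}

In this section we work in the Euclidean model. Let $I_L=[0,L]^m\times\{0\}$. A \emph{spanning chain} is an $\F$-chain $S$ in $\cO$ with $\partial S=\partial[I_L]$. Let $W_L$ be the event that one exists, and let $W_{L,b}$ be the event that one exists within distance $b$ of $I_L$. Following \cite{ACCFR}, define
\[
t(\Lambda):=\inf_{L\ge1}\ -L^{-m}\log\P_\Lambda(W_L).
\]
Thus
\begin{equation}\label{eq:wilson}
\P_\Lambda(W_L)\le e^{-t(\Lambda)L^m}\qquad\text{for all }L\ge1.
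\end{equation}

Spanning chains for adjacent cubes can be added. Harris' inequality therefore gives $\P_\Lambda(W_{iL})\ge\P_\Lambda(W_L)^{i^m}$ for all integers $i\ge1$. It follows that the infimum defining $t$ equals the lower limit as $L\to\infty$.

\begin{prop}\label{prop:tension}\
\begin{enumerate}
\item[(a)] The function $\theta=t/h$ extends to a positive continuous function on the admissible set. In the vacant phase $\theta(\infty)=\omega_k/\omega_d$, and in the occupied phase $\theta(0)=\vartheta_k/\omega_k$.
\item[(b)] For every admissible $\lambda$ and every $\eta>0$ there are $L$ and $b$ such that, for all $\Lambda$ near $\lambda$,
\[
\P_\Lambda(W_{L,b})\ge\exp\big(-(\theta(\lambda)+\eta)h(\Lambda)L^m\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $\pi$ be the orthogonal projection onto $\R^m$. If $S$ is a spanning chain, then $\pi_\#S-[I_L]$ is a compactly supported $m$-cycle in $\R^m$, so it is zero. Hence
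\begin{equation}\label{eq:project}
\pi(\spt S)\supset I_L .
\end{equation}

\noindent\textbf{Step 1:} Positivity, and a bound on the size of spanning chains.

Let $\Gamma_L$ be the set of sites within $11d\ell$ of $\partial I_L$, so that $|\Gamma_L|\le CL^{m-1}$. Apply Lemma \ref{lem:erase} to a spanning chain. The part of the result that lies outside the blocks of $\cl\Gamma_L$ is a cycle, and we discard it. So on $W_L$ there is a spanning chain in the blocks of $\cl\Gamma_L$.

By \eqref{eq:project} this forces $|\cl\Gamma_L|\ge cL^m$. Lemma \ref{lem:peierls} then gives $t(\Lambda)\ge ch(\Lambda)$.

On the other hand, \eqref{eq:force} gives $\P_\Lambda(W_L)\ge e^{-Ch(\Lambda)L^m}$. So we can choose $K$ such that $\P_\Lambda(|\cl\Gamma_L|>KL^m)\le\frac12\P_\Lambda(W_L)$ for large $L$.

For each possible value of $\cl\Gamma_L$ with at most $KL^m$ sites, take the closed $1$-neighborhood of its blocks. This gives a deterministic family $\cA_L$ of at most $e^{CL^m}$ sets, each of volume at most $CL^m$. Let $W_L^*$ be the event that there is a spanning chain whose closed $1$-neighborhood lies in a member of $\cA_L$. We have shown that
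\begin{equation}\label{eq:star}
\P_\Lambda(W_L^*)\ge\tfrac12\,\P_\Lambda(W_L).
\end{equation}

\noindent\textbf{Step 2:} The case $0<\lambda<\infty$.

Let $\eta>0$, and suppose that $\Lambda$ and $\Lambda'=\Lambda^{[\eta]}$ are both near $\lambda$. By monotonicity, $t(\Lambda')\le t(\Lambda)$. For the reverse bound, start from a sample with parameter $\Lambda'$ that lies in $W_L^*$, and fix a corresponding $A\in\cA_L$.

In the vacant phase we pass to $\Lambda$ by adding an independent Poisson process. It misses $A$ with probability at least $e^{-C\eta L^m}$.

In the occupied phase we pass to $\Lambda$ by keeping each point with probability $e^{-\eta}$. By the Poisson tail bound and a union bound over $\cA_L$, there is $K'$ such that every member of $\cA_L$ holds at most $K'L^m$ points, outside an event of probability at most $\frac14\P_{\Lambda'}(W_L)$. Outside this event, all the points of $A$ are kept with probability at least $e^{-K'\eta L^m}$.

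In both phases the spanning chain survives if the sample in $A$ is unchanged. So \eqref{eq:star} gives
\[
\P_\Lambda(W_L)\ge\tfrac14e^{-C\eta L^m}\P_{\Lambda'}(W_L),
\]
and hence $t(\Lambda)\le t(\Lambda')+C\eta$. This proves continuity at $\lambda$.

For (b), choose $L$ that nearly attains $t(\lambda)$, and then choose $b$ large. The event $W_{L,b}$ depends on a bounded region, so its probability is continuous in $\Lambda$.

\medskip\noindent\textbf{Step 3:} The case $\lambda=\infty$.

The chain $[I_L]$ is itself vacant if the product of $[-1,L+1]^m$ with the unit $k$-ball contains no sample point. Thus
\[
\P_\Lambda(W_{L,0})\ge\exp\Big(-\frac{\omega_k}{\omega_d}\,\Lambda(L+2)^m\Big).
\]
Taking $L$ large gives $\limsup t(\Lambda)/\Lambda\le\omega_k/\omega_d$, and also (b).

Conversely, fix a small $\eps>0$ and a cubical grid whose cubes have diameter $\eps$. On $W_L^*$, consider the union of the grid cubes contained in the closed $1$-neighborhood of the spanning chain. This union holds no sample point. It lies in a member of $\cA_L$, so it has at most $e^{C(\eps)L^m}$ possible values.

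It also contains the $(1-\eps)$-neighborhood of the chain. By \eqref{eq:project}, it therefore meets every fiber of $\pi$ over $I_L$ in a set containing a $k$-ball of radius $1-\eps$. By Fubini's theorem its volume is at least $\omega_k(1-\eps)^kL^m$. A union bound and \eqref{eq:star} now give
\[
t(\Lambda)\ge(1-\eps)^k\frac{\omega_k}{\omega_d}\,\Lambda-C(\eps).
\]

\noindent\textbf{Step 4:} The case $\lambda=0$.

Here $m=k$. For large $L$ and small $\eps$, the cube $I_L$ can be covered by $\nu\le(\vartheta_k/\omega_k+\eta/2)L^k$ balls of radius $1-2\eps$. If there is a sample point within $\eps$ of each center, then $I_L\subset\cO$. By Harris' inequality this has probability at least $(c(\eps)\Lambda)^\nu$. This gives $\limsup t/h\le\vartheta_k/\omega_k$, and also (b).

Conversely, suppose that $W_L^*$ holds, with the set $A\in\cA_L$. By \eqref{eq:project}, the projections of the balls centered in $A$ cover $I_L$. Repeating this cover periodically gives a covering of $\R^k$. So $A$ holds at least $\nu'=\lceil\vartheta_kL^k/\omega_k\rceil$ sample points, and
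\[
\P_\Lambda(W_L^*)\le e^{CL^k}\,\frac{(C\Lambda L^k)^{\nu'}}{\nu'!}\le(C\Lambda)^{\nu'} .
\]
With \eqref{eq:star}, this gives $t(\Lambda)\ge(\vartheta_k/\omega_k)\log(1/\Lambda)-C$.
\end{proof}

%=====================================================================
\section{The Probability of a Cycle -- Upper Bound}\label{sec:upper}

We return to the manifold $M$. The main result of this section is the following.

\begin{prop}\label{prop:upper}
Let $\cS$ be a set of $m$-dimensional $G$-cycles in $M$ that is closed in the flat norm, and let $K>0$. Then
\[
\limsup\frac1v\log\P\big(\cO_r\text{ contains a $K$-tame cycle from }\cS\big)\le-\theta(\lambda)\inf_{T\in\cS}\Area(T).
\]
\end{prop}

By compactness, it reduces to a local estimate.

\begin{lem}\label{lem:localbound}
Let $T$ be an $m$-dimensional $G$-cycle in $M$, and let $K,\eps>0$. Let $F_\zeta$ be the event that $\cO_r$ contains a $K$-tame cycle $Z$ with $\cF(Z-T)<\zeta$. There is $\zeta>0$ such that
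\[
\limsup\frac1v\log\P(F_\zeta)\le-\theta(\lambda)\Area(T)+\eps .
\]
\end{lem}

\begin{proof}
Fix a small $\eta>0$, and take $\phi_i$, $a_i$, $D_i$ and $g_i$ from Lemma \ref{lem:flat}. Choose compact cubes $\Omega_i'\subset\Omega_i$ that contain $[-a_i,a_i]^d$ in their interiors. Then choose $\zeta\le\eta$ so small that
\[
\sum_i\frac{\zeta}{\eta a_i}\le\eta .
\]
In this proof $C$ may depend on $\Area(T)$. The terms written as $O(r^{1-m})$ may also depend on $K$, $\eta$ and the charts, but not on the sample.

Suppose that $F_\zeta$ holds. Then
\begin{equation}\label{eq:decomp}
Z=\sum_ig_i\,\phi_{i\#}[D_i]+R+\partial Q,
\qquad\Area(R)\le2\eta,\quad\Area(Q)\le\zeta .
\end{equation}

\noindent\textbf{Step 1:} We cut $Z$ into pieces.

Define $u_i=|\phi_i^{-1}|_\infty$ on $\phi_i([-a_i,a_i]^d)$, and $u_i=a_i$ elsewhere. This function is $3$-Lipschitz. So a ball of radius $r$ meets the level set $\{u_i=s\}$ only for $s$ in an interval of length $6r$. Since $Z$ is tame, it is covered by at most $Kr^{-m}$ such balls.

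Averaging over $s$ and using (G3), we find $s_i\in((1-\eta)a_i,a_i)$ such that $\langle Z,u_i,s_i\rangle$ has finite mass and
\[
\Area\langle Q,u_i,s_i\rangle\le\frac{C\zeta}{\eta a_i},
\qquad
N_r\big(\spt Z\cap\{u_i=s_i\}\big)=O(r^{1-m}).
\]
Let $V_i=\{u_i<s_i\}$, and let $D_i'=\{x\in D_i:|x|_\infty\ge s_i\}$. Define
\[
R_i=R\res V_i-\langle Q,u_i,s_i\rangle-g_i\,\phi_{i\#}[D_i'] .
\]
Restricting \eqref{eq:decomp} to $V_i$ gives
\[
Z\res V_i=g_i\,\phi_{i\#}[D_i]+R_i+\partial(Q\res V_i).
\]
Taking boundaries, we get
\begin{equation}\label{eq:bdry}
\partial R_i=\partial(Z\res V_i)-g_i\,\phi_{i\#}\partial[D_i].
\end{equation}
Since $Z$ is a cycle, the first term on the right is the slice $\langle Z,u_i,s_i\rangle$. Therefore $N_r(\spt\partial R_i)=O(r^{1-m})$.

The sets $V_i$ are disjoint, and $D_i'$ has area at most $m\eta|D_i|$. By \eqref{eq:areas} and the choice of $\zeta$, we conclude that $\sum_i\Area(R_i)\le C\eta$.

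\medskip\noindent\textbf{Step 2:} We repair the pieces.

Let $R_i'$ be obtained from $R_i$ by Lemma \ref{lem:thin}. For small $r$ it lies in $\phi_i(\Omega_i')$, and the set $A=\bigcup_i\spt R_i'$ satisfies
\[
N_r(A)\le C\eta r^{-m}+O(r^{1-m})\le C\eta r^{-m}.
\]
By \eqref{eq:bdry}, the chain $Z\res V_i-R_i'$ has boundary $g_i\,\phi_{i\#}\partial[D_i]$. Apply to it a linear map $G\to\F$ that sends $g_i$ to $1$. This gives an $\F$-chain in $(\cO_r\cup A)\cap\phi_i(\Omega_i')$ with boundary $\phi_{i\#}\partial[D_i]$.

Let $\cE_i$ be the family of open sets $O$ such that $\phi_{i\#}\partial[D_i]$ bounds an $\F$-chain in $O\cap\phi_i(\Omega_i')$. This family does not depend on the sample. We have shown that every open set containing $\cO_r\cup A$ belongs to $\bigcap_i\cE_i$. By Lemma \ref{lem:sprinkle},
\[
\P_n(F_\zeta)\le e^{C\eta\log(2/\eta)v}\ \P_{n^{[\eta]}}\Big(\cO_r\in\bigcap_i\cE_i\Big).
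\]

\noindent\textbf{Step 3:} We compare with the Euclidean model.

The compact sets $\phi_i(\Omega_i')$ are disjoint. So for small $r$ the events $\{\cO_r\in\cE_i\}$ are independent. Put $\Lambda'=\Lambda^{[(2d+1)\eta]}$ and $r'=r^{[\eta]}$. By Lemma \ref{lem:compare} and \eqref{eq:wilson},
\[
\P_{n^{[\eta]}}(\cO_r\in\cE_i)\le\P_{\Lambda'}\big(W_{2a_i/r'}\big)\le\exp\big(-t(\Lambda')|D_i|(r')^{-m}\big).
\]
Multiplying these bounds and using \eqref{eq:areas}, we get
\[
\limsup\frac1v\log\P(F_\zeta)\le C\eta\log(2/\eta)-e^{-C\eta}\,\theta\big(\lambda^{[(2d+1)\eta]}\big)\big(\Area(T)-\eta\big).
\]
By Proposition \ref{prop:tension}(a), the right-hand side tends to $-\theta(\lambda)\Area(T)$ as $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:upper}]
By (G2), the cycles of $\cS$ with area at most $K$ form a compact set. Given $\eps>0$, cover it by finitely many of the flat balls provided by Lemma \ref{lem:localbound}, with centers in $\cS$. A union bound gives the claim up to $\eps$, and $\eps$ is arbitrary.
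\end{proof}

%=====================================================================
\section{The Probability of a Cycle -- Lower Bound}\label{sec:lower}

\begin{prop}\label{prop:lower}
For every $m$-dimensional $G$-cycle $T$ in $M$,
\[
\liminf\frac1v\log\P\big(\cO_r\text{ contains a cycle homologous to }T\big)\ge-\theta(\lambda)\Area(T).
\]
\end{prop}

\begin{proof}
Fix a small $\eta>0$, and take $\phi_i$, $D_i$ and $g_i$ from Lemma \ref{lem:flat}. Put $r'=r^{[-\eta]}$, $\Lambda'=\Lambda^{[-2d\eta]}$ and $\lambda'=\lambda^{[-2d\eta]}$. Choose $L$ and $b$ by Proposition \ref{prop:tension}(b), applied at $\lambda'$.

In each $D_i$, take a largest subcube $\tilde D_i$ that is tiled by cubes of side $Lr'$. By \eqref{eq:areas}, the total number of tiles is at most $e^{2m\eta}(\Area(T)+\eta)(Lr)^{-m}$.

For a tile $q\subset D_i$, let $F_q$ be the event that there is an $\F$-chain $S_q$ in $\cO_r\cap\phi_i(\Omega_i)$ with $\partial S_q=\phi_{i\#}\partial[q]$. For small $r$, the $br'$-neighborhood of $D_i$ lies in a fixed compact subset of $\Omega_i$. So Lemma \ref{lem:compare} gives
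\[
\P(F_q)\ge\P_{\Lambda'}(W_{L,b})\ge\exp\big(-(\theta(\lambda')+\eta)h(\Lambda')L^m\big).
\]

Next, consider the deterministic remainder
\[
R=T-\sum_ig_i\,\phi_{i\#}[\tilde D_i].
\]
For small $r$ its area is at most $2\eta$. Since $T$ is a cycle, $\partial R$ is supported on the sets $\phi_i(\partial\tilde D_i)$, so $N_r(\spt\partial R)=O(r^{1-m})$. Let $R'$ be given by Lemma \ref{lem:thin}. Then $N_r(\spt R')\le C\eta r^{-m}$, and \eqref{eq:force} gives
\[
\P(\spt R'\subset\cO_r)\ge e^{-C\eta v}.
\]

Suppose that this event and all the events $F_q$ hold. Then
\[
Z=R'+\sum_ig_i\sum_{q\subset D_i}S_q
\]
is a chain in $\cO_r$, and
\[
Z-T=(R'-R)+\sum_ig_i\sum_{q\subset D_i}\big(S_q-\phi_{i\#}[q]\big).
\]
The first term is a boundary. Each of the other terms is a cycle in a contractible set $\phi_i(\Omega_i)$, so it is a boundary too. Hence $Z$ is a cycle homologous to $T$.

By Harris' inequality, the lower limit in the statement is at least
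\[
-C\eta-e^{C\eta}\big(\theta(\lambda')+\eta\big)\big(\Area(T)+\eta\big).
\]
Letting $\eta\to0$ completes the proof.
\end{proof}

%=====================================================================
\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:cond}]
Define $\tau_k=t$ in the vacant phase and $\sigma_k=t$ in the occupied phase. Their positivity, continuity and asymptotics are given by Proposition \ref{prop:tension}(a).

It is enough to prove the remaining statements along subsequences on which $\Lambda$ converges in $[0,\infty]$. The limit $\lambda$ is then admissible, and $t(\Lambda)r^{-m}\sim\theta(\lambda)v$. Let $F$ be the event in part (a) or (b), according to the phase, and put $\mathfrak s=\sys_m^{(j)}(M)$. We must show that $v^{-1}\log\P(F)\to-\theta(\lambda)\mathfrak s$.

By Lemma \ref{lem:duality}, for every $\eta>0$,
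\begin{equation}\label{eq:sandwich}
\{\rk_m(\cO_r)\ge j\}\ \subset\ F\ \subset\ \{\rk_m(\cO_{r^{[\eta]}})\ge j\}.
\end{equation}

\noindent\textbf{Lower bound:}
Apply Proposition \ref{prop:lower} to a minimizing cycle. With \eqref{eq:sandwich}, this gives
\begin{equation}\label{eq:final_lower}
\liminf\frac1v\log\P(F)\ge-\theta(\lambda)\mathfrak s .
\end{equation}

\noindent\textbf{Upper bound:}
Let $\cS\subset\cI$ be closed, and let $\eta$ be small. Let $F(\cS,\eta)$ be the event that $F$ holds, but $\cO_{r^{[2\eta]}}$ contains no cycle from $\cI\setminus\cS$.

Apply Proposition \ref{prop:tame} at the radius $r^{[\eta]}$, with $H$ arbitrarily large. Outside its exceptional event, $F(\cS,\eta)$ implies that $\cO_{r^{[2\eta]}}$ contains a tame cycle from $\cS$. Now apply Proposition \ref{prop:upper} at the radius $r^{[2\eta]}$. This change of radius replaces $\lambda$ by $\lambda^{[2d\eta]}$, changes $v$ by a factor of at most $e^{C\eta}$, and changes the tameness constant by a bounded factor. Hence
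\begin{equation}\label{eq:final_upper}
\limsup\frac1v\log\P\big(F(\cS,\eta)\big)\le-e^{-C\eta}\,\theta\big(\lambda^{[2d\eta]}\big)\inf_{T\in\cS}\Area(T).
\end{equation}
We have $F(\cI,\eta)=F$. Taking $\cS=\cI$ and letting $\eta\to0$ gives the upper bound that matches \eqref{eq:final_lower}. This proves Theorem \ref{thm:main}.

\medskip\noindent\textbf{The conditioned sample:}
Let $\cS$ be the set of essential cycles at flat distance at least $\eps$ from every minimizing cycle. This set is closed and contains no minimizer. By (G2), we have $\inf_\cS\Area>\mathfrak s$, where the infimum of the empty set is $\infty$.

For small $\eta$, the bounds \eqref{eq:final_lower} and \eqref{eq:final_upper} then show that $\P(F(\cS,\eta)\mid F)\to0$. So with conditional probability tending to $1$, the set $\cO_{r^{[2\eta]}}$ contains a cycle within $\eps$ of a minimizer. Taking $\eta$ small enough that also $|r^{[2\eta]}-r|\le\eps r$ proves Theorem \ref{thm:cond}.
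\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:persistent}]
If the balls of radius $s$ cover $M$, then $H_k(\cC_s)\to H_k(M)$ is an isomorphism, and so $\beta_k(r,s)=\gamma_k(r)$. A union bound over a fixed $(s/2)$-net shows that they fail to cover with probability at most $Ce^{-cn}$.

By Theorem \ref{thm:main}(a), the event $\gamma_k(r)\ne\beta_k(M)$ has probability $e^{-O(nr^k)}=e^{-o(n)}$. The failure of coverage is therefore negligible, and the first statement follows. The second follows from $\tau_k(\Lambda)\sim\omega_k\Lambda/\omega_d=\omega_knr^d$.
\end{proof}

%=====================================================================
\section{Discussion}\label{sec:disc}

The thresholds in \cite{BO,Bob} are decided by small holes, and at that scale every Riemannian manifold looks flat. The loss of a giant cycle is a global event. This is why its probability sees the systoles, and why the laws of the birth times of the giant cycles determine all the numbers $\sys_m^{(j)}(M)$ with $0<m<d$.

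Corollary \ref{cor:persistent} also shows how much is lost by arguing through coverage. At the scale $\Lambda\approx\log n$ of homological connectivity, such arguments give at best a polynomially small error probability. The true one is
\[
\exp\big(-\Theta(n^{1-k/d}(\log n)^{k/d})\big).
\]

Our results have two limitations. The first is the restriction to finite fields, which comes from the compactness in (G2). The second is that for $k\ge2$ we say nothing about $\Lambda\in[\lambda_c,\bar\lambda_c]$. This restriction enters only through Section \ref{sec:local}. When both phases percolate, we do not show that a cycle can be confined to a region of bounded area, except for vacant hypersurfaces. We expect the formulas to remain valid.

\begin{con}
Let $\tau_k$ and $\sigma_k$ be defined for all $\lambda>0$ as in Section \ref{sec:tension}. For constant $\Lambda$, the formula of Theorem \ref{thm:main}(a) holds in the interior of $\{\tau_k>0\}$, and that of Theorem \ref{thm:main}(b) holds in the interior of $\{\sigma_k>0\}$.
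\end{con}

It would also be interesting to find the constant that replaces $\omega_k$ for the Vietoris--Rips complex. There the cheapest region to empty around a minimal cycle need not be a round tube.

%=====================================================================
\end{document}
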